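\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{mathrsfs}
\usepackage[headings]{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{discussion}[equation]{Discussion}
\newtheorem{setup}[equation]{Setup}

\newcommand{\fraka}{{\mathfrak a}}
\newcommand{\frakb}{{\mathfrak b}}
\newcommand{\frakc}{{\mathfrak c}}
\newcommand{\frakm}{{\mathfrak m}}
\newcommand{\frakp}{{\mathfrak p}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\bA}{\mathbb A}
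\newcommand{\bB}{\mathbb B}
\newcommand{\bD}{\mathbb D}
\newcommand{\bP}{\mathbb P}
\newcommand{\Rees}{\mathscr R}
\newcommand{\LL}{\mathbf L}
\newcommand{\RR}{\mathbf R}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\image}{Im}
\DeclareMathOperator{\homology}{H}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title[Normal Cohen-Macaulay blow-up rings]{Normal Cohen-Macaulay blow-up
rings and resolution in codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{13A30; 14E15; 13H10; 13A35}
\keywords{Rees algebras, Macaulayfication, resolution of singularities}

\begin{abstract}
We construct blow-ups with mild singularities in every dimension and
characteristic. Let $X$ be a normal quasi-projective variety over an infinite
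perfect field. We first show that $X$ has a normal blow-up that is regular in
codimension three. In particular, every fourfold has a projective modification
with only isolated singularities. Next we show that $X$ has a normal Gorenstein
blow-up. Both are centred in the singular locus. Finally, a normal domain $R$
essentially of finite type over the field has an ideal with prescribed radical
$\sqrt{\fraka}\neq0$ and normal Cohen-Macaulay Rees algebra if and only if $R$
is Cohen-Macaulay outside $V(\fraka)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Bbbk$ be an infinite perfect field and $R$ a normal domain essentially of
finite type over $\Bbbk$. For an $R$-ideal $I$, denote the Rees algebra $R[It]$
by $\Rees(I)$. In positive characteristic, criteria for the $F$-rationality of
$\Rees(I)$ and of its normalization have been given by N.~Hara, K.-i.~Watanabe
and K.-i.~Yoshida~\cite{HWY}, by M.~Koley and M.~Kummini~\cite{KoleyKummini},
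and by N.~Kotal and Kummini~\cite{KotalKummini}. The criteria
in~\cite{KotalKummini} start from an ideal whose normalized Rees algebra is
already Cohen-Macaulay, or whose blow-up is already $F$-rational. We take up
the question that precedes them: how good can $\Rees(I)$ and $\Proj\Rees(I)$
be made by choosing $I$?

Regular blow-ups exist in dimension at most three, by work of
J.~Lipman~\cite{Lip78} and of V.~Cossart and O.~Piltant~\cite{CP08,CP09}. In
higher dimension one can make a blow-up normal, or, by a theorem of
T.~Kawasaki~\cite{Kaw00} extended by K.~\v Cesnavi\v cius~\cite{Ces}, one can
make it Cohen-Macaulay. As far as we know, it has been open in positive
characteristic whether one can have both properties at once, and whether one
can achieve regularity in codimension two. We settle both questions. A
\emph{variety} is an integral quasi-projective $\Bbbk$-scheme.

\begin{theorem}
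\label{theorem:codim3}
Let $X$ be a normal variety. There is an ideal sheaf $I$ with
$V(I)\subseteq\Sing X$ such that $\Bl_IX$ is normal and its singular locus has
codimension at least four.
\end{theorem}

The codimension here is measured on the blow-up. It is easy to resolve $X$ over
its points of codimension at most three, but doing so can create singular loci
of codimension two over the deeper points. The content of the theorem is that
these can be removed. The theorem and its proof give the following.

\begin{corollary}
\label{corollary:isolated}
\begin{enumerate}
\item Every four-dimensional variety is the image of a projective birational
morphism from a normal variety with finitely many singular points.
\item Suppose that every normal isolated singularity of dimension at most $n$,
essentially of finite type over a perfect extension of $\Bbbk$, is resolved by
blowing up an ideal primary to the maximal ideal. Then every $n$-dimensional
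variety has a projective resolution of singularities.
\end{enumerate}
\end{corollary}

Our second result gives normality and the Gorenstein property simultaneously.

\begin{theorem}
\label{theorem:gorenstein}
Let $X$ be a normal variety. There is an ideal sheaf $I$ with
$V(I)\subseteq\Sing X$ such that $\Bl_IX$ is normal and Gorenstein.
\end{theorem}

For the Rees algebra itself we have an exact criterion. It does not follow from
resolution of singularities, even in characteristic zero: there, a
Cohen-Macaulay Rees algebra with regular $\Proj$ forces $R$ to have rational
singularities.

\begin{theorem}
\label{theorem:rees}
Let $R$ be a normal domain essentially of finite type over $\Bbbk$ and $\fraka$
a non-zero ideal. The following are equivalent:
\begin{enumerate}
\item $R_\frakp$ is Cohen-Macaulay for every prime
$\frakp\not\supseteq\fraka$.
\item There is an ideal $I$ with $\sqrt I=\sqrt\fraka$ such that $\Rees(I)$ is
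normal and Cohen-Macaulay.
\end{enumerate}
\end{theorem}

Thus a local ring $(R,\frakm)$ of this kind has an $\frakm$-primary ideal with
normal Cohen-Macaulay Rees algebra exactly when its punctured spectrum is
Cohen-Macaulay. If the radical is not prescribed, the proof also works in mixed
characteristic.

\begin{theorem}
\label{theorem:local}
Let $R$ be an excellent normal local domain that is a quotient of a Gorenstein
local ring. Then $\Rees(I)$ is normal and Cohen-Macaulay for some non-zero
ideal $I$.
\end{theorem}

Without normality, Theorem~\ref{theorem:local} is due to Kawasaki~\cite{Kaw02}.
In dimension two, normal Cohen-Macaulay Rees algebras are provided by the
$p_g$-ideals of T.~Okuma, Watanabe and Yoshida~\cite{OWY}.
M.~Brodmann~\cite{Bro} constructed normal Cohen-Macaulay models of normal
varieties with finitely many non-Cohen-Macaulay points. We use Kawasaki's
products of ideals, and, like Brodmann, we blow up one parameter fewer than the
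dimension.

We do not settle the existence of $F$-rational blow-ups in dimension four or
more. In positive characteristic, the blow-up in Theorem~\ref{theorem:codim3}
is $F$-rational in codimension three, but we do not show that it is
Cohen-Macaulay. The blow-up in Theorem~\ref{theorem:gorenstein} may be singular
in codimension two.

Section~\ref{section:prelims} recalls what we need about blow-ups and linear
systems. Theorem~\ref{theorem:codim3} and Corollary~\ref{corollary:isolated}
are proved in Section~\ref{section:codim3}. Section~\ref{section:prelimsII}
studies a tower of blow-ups, which is used for Theorems~\ref{theorem:rees}
and~\ref{theorem:local} in Section~\ref{section:rees}. The two constructions
are combined in Section~\ref{section:gorenstein} to prove
Theorem~\ref{theorem:gorenstein}.

\section{Preliminaries}
\label{section:prelims}

All schemes are noetherian and finite-dimensional.

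\subsection{Blow-ups}

A blow-up $\Bl_IX$ is \emph{centred in} a closed set $W$ if $V(I)\subseteq W$.
We write $\cO(1)=I\cO_{\Bl_IX}$. We use the following standard facts; for the
first two see~\cite[Part~I, \S5]{RG}.
\begin{enumerate}
\item[(B1)] A blow-up centred in $W$, followed by one centred in the preimage
of $W$, is a blow-up centred in $W$.
\item[(B2)] A proper birational morphism that is an isomorphism outside $W$ is
dominated by a blow-up centred in $W$.
\item[(B3)] If $X$ is reduced, excellent and normal outside $V(I)$, then the
normalization of $\Bl_IX$ is the blow-up of $\overline{I^e}$ for some $e\geq1$.
\end{enumerate}

\begin{lemma}
\label{lemma:artinrees}
Let $A$ be a ring, $x_1,\ldots,x_r\in A$, $V=\Spec A/(x_1,\ldots,x_r)$ and
$\frakb$ an ideal. Put $I=(x_1,\ldots,x_r)+\frakb^N$. For $N\gg0$, the zero
scheme of the sections $x_1t,\ldots,x_rt$ of $\cO(1)$ on $\Proj A[It]$ is
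$\Bl_\frakb V$.
\end{lemma}

\begin{proof}
Write $J=(x_1,\ldots,x_r)$. By the Artin-Rees lemma, for $N\gg0$ we have
$\frakb^{Nj}\cap J\subseteq\frakb^{N(j-1)}J$ for all $j\geq1$. Since
$I^j=JI^{j-1}+\frakb^{Nj}$, it follows that $I^j\cap J=JI^{j-1}$. Hence
$A[It]/(Jt)$ agrees with the Rees algebra of $\frakb^N(A/J)$ in positive
degrees.
\end{proof}

The next criterion is Lipman's~\cite{Lip94}.

\begin{lemma}
\label{lemma:lipman}
Let $R$ be a normal domain with a dualizing complex and $I\neq0$ an ideal.
Suppose that $Y=\Proj\Rees(I)$ is normal and Cohen-Macaulay and that
$\homology^i(Y,\cO_Y)=0$ for $i>0$. Then $\Rees(I^N)$ is normal and
Cohen-Macaulay for $N\gg0$.
\end{lemma}

\begin{proof}
For $N\gg0$ we have $\Rees(I^N)=\bigoplus_{j\geq0}\homology^0(Y,\cO(jN))$,
which is normal. The Cohen-Macaulay scheme
$T=\Spec_Y\bigoplus_{j\geq0}\cO(jN)$ has a proper birational map $\rho$ to
$\Spec\Rees(I^N)$. By the hypothesis and Serre vanishing,
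$\RR\rho_*\cO_T=\cO$. By duality,
$\RR\rho_*\omega_T=\bigoplus_{j\geq1}\RR\Gamma(Y,\omega_Y(jN))$ is a dualizing
complex for $\Rees(I^N)$. It is concentrated in one degree when $N\gg0$.
\end{proof}

\subsection{Bertini theorems}
\label{subsection:bertini}

Let $S$ be a variety with an ample line bundle $L$ and let $\fraka$ be an ideal
sheaf. For $b\gg0$, some finite-dimensional space of sections of
$\fraka\otimes L^b$ defines an immersion of $S\smallsetminus V(\fraka)$ into a
projective space. A general such section avoids any given finite set of points
of $S\smallsetminus V(\fraka)$. It meets a given regular (respectively, normal)
subscheme of $S\smallsetminus V(\fraka)$ in a regular (respectively, normal)
scheme; see~\cite{Sei} for normality.

For Theorem~\ref{theorem:local} we use the local version
in~\cite[Satz~2.1]{Fle} and~\cite{Tri}. Given a proper ideal $\fraka$ of a
local ring and finitely many primes not containing $\fraka$, there is
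$x\in\fraka$ outside these primes with $x\notin\frakp^{(2)}$ for every prime
$\frakp\not\supseteq\fraka$.

\subsection{Semi-ample line bundles}

We need the Zariski-Fujita theorem~\cite{Fuj} over a ring. We include a proof,
along the lines of L.~Ein's~\cite{Ein}.

\begin{lemma}
\label{lemma:fujita}
Let $Y$ be projective over a ring $R$, $\cL$ a line bundle on $Y$ and $H$ the
zero scheme of sections $x_1,\ldots,x_r$ of $\cL$. If $\cL|_H$ is ample, then
$\cL^j$ is globally generated for $j\gg0$.
\end{lemma}

\begin{proof}
For a coherent sheaf $\cF$, put
$M^i(\cF)=\bigoplus_{j\geq0}\homology^i(Y,\cF\otimes\cL^j)$. We claim that
$M^i(\cF)$ is finitely generated over the polynomial ring $R[x_1,\ldots,x_r]$
for $i\geq1$. Suppose that $x_{s+1},\ldots,x_r$ annihilate $\cF$, and use
induction on $s$. The case $s=0$ is Serre vanishing on $H$. For $s>0$, let
$\mathcal K$ and $\mathcal C$ be the kernel and cokernel of
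$x_s\colon\cF\otimes\cL^{-1}\to\cF$. In positive degrees,
$M^i(\cF)/x_sM^i(\cF)$ is an extension of a submodule of $M^i(\mathcal C)$ by a
submodule of $M^{i+1}(\mathcal K)$. The claim follows by induction and the
graded Nakayama lemma.

The cokernel of $M^0(\cO_Y)\to M^0(\cO_H)$ embeds in $M^1(I_H)$ and is
annihilated by all the $x_i$. So it vanishes in large degrees, and $\cL^j$ is
generated along $H$ for $j\gg0$. Away from $H$ it is generated by the $x_i^j$.
\end{proof}

\subsection{Isolated singularities}

Denote by $\Res(d)$ the following statement. If $(A,\frakm)$ is a
$d$-dimensional normal local ring, essentially of finite type over a perfect
extension of $\Bbbk$, with regular punctured spectrum, then some
$\frakm$-primary ideal has regular blow-up.

\begin{proposition}
\label{proposition:res}
$\Res(2)$ and $\Res(3)$ hold.
\end{proposition}

\begin{proof}
If $A$ is regular, blow up $\frakm$. In characteristic zero use Hironaka's
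theorem. In dimension two, $A$ is resolved by normalized blow-ups of closed
points~\cite{Lip78}; apply (B1) and (B3).

In dimension three we follow J.~Koll\'ar and J.~Witaszek~\cite{KW}. The ring
$A$ is a local ring of a threefold over a finitely generated extension of a
perfect field. By~\cite{CP08,CP09} there is a projective resolution
$Y\to\Spec A$ that is an isomorphism over the punctured spectrum. By (B2) it is
dominated by the blow-up $Y_1$ of an $\frakm$-primary ideal $\fraka$. Ideals on
regular threefolds can be principalized~\cite[Proposition~4.4]{CP08}, so there
is a regular blow-up $Y_2=\Bl_{\frakb}Y$, centred in the closed fibre, on which
$\fraka$ is invertible. Then $Y_2\to Y$ factors through $Y_1$, and
$Y_2=\Bl_{\frakb\cO_{Y_1}}Y_1$. Now apply (B1).
\end{proof}

\section{Proof of Theorem~\ref{theorem:codim3}}
\label{section:codim3}

The idea is to resolve many transversal slices of the singular locus, and then
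to contract the singular locus by a morphism that leaves the resolved slices
untouched.

\begin{setup}
\label{setup:pinch}
Let $R=\cO_{X,\xi}$ be a local ring of a normal variety $X$, and let
$h=\dim R$. Let $2\leq d\leq h$, put $r=h-d$, and assume $\Res(d)$. Let $I_0$
be a non-zero $R$-ideal whose blow-up $X_0$ is normal, with singular locus
$\Gamma$ of codimension at least $d$.
\end{setup}

\begin{discussion}
\label{discussion:slices}
Assume that $r\geq1$. After shrinking $X$ to an affine neighbourhood of $\xi$,
the scheme $X_0$ is the base change to $R$ of a normal blow-up $\mathcal X$ of
$X$ whose singular locus has codimension at least $d$. Choose a
finite-dimensional $\Bbbk$-subspace $\Lambda\subseteq I_0$ of sections of
$\cO_{\mathcal X}(1)$ that defines an immersion of $\mathcal X$. Let
$\ell_0,\ldots,\ell_r\in\Lambda$ be general. For $c=(c_1,\ldots,c_r)\in\bA^r$
put
\[
V_c=V(\ell_1-c_1\ell_0,\ldots,\ell_r-c_r\ell_0).
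\]
By Bertini's theorems, for every geometric point $c$ of a dense open subset of
$\bA^r$, the linear section $V_c$ of $\mathcal X$ is normal of codimension $r$,
is smooth outside $\Sing\mathcal X$, and meets $\Sing\mathcal X$ in a set of
codimension at least $h$ in $\mathcal X$. Also,
$V(\ell_0,\ldots,\ell_r)\cap\Sing\mathcal X$ has codimension greater than $h$.

Points of $X_0$ have codimension at most $h$, with equality exactly at the
closed points. So, on $X_0$, the set $V_c\cap\Gamma$ consists of finitely many
closed points. At each of them $\ell_0\neq0$, and $V_c$ is normal of dimension
$d$ with regular punctured spectrum.
\end{discussion}

\begin{lemma}
\label{lemma:uniform}
There are an integer $M$ and a dense open set $\Omega\subseteq\bA^r$ such that
for each $c\in\Omega(\Bbbk)$ there is an ideal sheaf $\frakc_c$ on $X_0$ with
the following properties:
\begin{enumerate}
\item $\frakc_c\supseteq I_{V_c}+I_\Gamma^M$.
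\item On $\Bl_{\frakc_c}X_0$, the zero scheme of the $\ell_i-c_i\ell_0$,
regarded as sections of the invertible sheaf $I_0\frakc_c\cO$, is regular of
codimension $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $c$ as in Discussion~\ref{discussion:slices}. By $\Res(d)$ there is an
ideal $\frakb$ on $X_0$ with $V(\frakb)=V_c\cap\Gamma$ and $\Bl_\frakb V_c$
regular. By Lemma~\ref{lemma:artinrees}, $\frakc_c=I_{V_c}+\frakb^N$ satisfies
(2) for $N\gg0$. It satisfies (1) for some $M$. It remains to make $M$
independent of $c$.

Let $\Bbbk'$ be the perfect closure of $\Bbbk(t_1,\ldots,t_r)$. Carry out the
construction over $\Bbbk'$, with $c=(t_1,\ldots,t_r)$ and with $\xi$ replaced
by the generic point $\xi'$ of $\overline{\{\xi\}}_{\Bbbk'}$. The resulting
ideal $\frakc$ extends over a neighbourhood $U$ of $\xi'$ in $X_{\Bbbk'}$.
After shrinking $U$, it satisfies (1) for some $M$, and the zero scheme in (2)
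is smooth over the perfect field $\Bbbk'$ and has codimension $r$.

These data are defined over a dense open subset $\Omega'$ of
$\Spec\Bbbk[t_1^{1/q},\ldots,t_r^{1/q}]$, where $q$ is a power of the
characteristic exponent. Shrink $\Omega'$ so that the zero scheme is smooth
over $\Omega'$, the blow-up commutes with passage to fibres (by generic
flatness), and the fibre of $U$ over each $\Bbbk$-point contains $\xi$. Since
$\Bbbk$ is perfect, $\Omega'\to\bA^r$ is a bijection on $\Bbbk$-points onto an
open set $\Omega$. The specializations of $\frakc$ are the required ideals.
\end{proof}

\begin{proposition}
\label{proposition:pinch}
Assume Setup~\ref{setup:pinch}. There are $e\geq1$ and an ideal
$I\subseteq I_0^e$, with $I_0^e/I$ of finite length, such that
$Y=\Proj\Rees(I)$ is normal and is regular at every point of the closed fibre
that has codimension at most $d$ in $Y$.
\end{proposition}

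\begin{proof}
Suppose that $r=0$. Then $\Gamma$ is a finite set of closed points, and by
$\Res(d)$ there is a regular blow-up $Y=\Bl_\frakc X_0$ centred in $\Gamma$.
For $a\gg0$ the sheaf $\cL=I_0^a\frakc\cO_Y$ is ample. Take
$I=\homology^0(Y,\cL^j)$ with $j\gg0$, and $e=aj$.

Now let $r\geq1$, and take $M$ and $\Omega$ from Lemma~\ref{lemma:uniform}.
Choose $a\geq2$ such that $I_\Gamma^M\otimes\cO_{X_0}(a-1)$ is globally
generated. Choose general subsets $C_1,\ldots,C_r\subseteq\Bbbk$ with $a$
elements each, so that $C=C_1\times\cdots\times C_r\subseteq\Omega$. Put
\[
x_i=\prod_{\gamma\in C_i}(\ell_i-\gamma\ell_0)\in I_0^a,
\qquad
\frakc=\prod_{c\in C}\frakc_c .
\]
The common zero set of the $x_i$ on $X_0$ is $\bigcup_{c\in C}V_c$. The finite
sets $V_c\cap\Gamma$ are pairwise disjoint, since $\ell_0$ does not vanish on
them. Hence the $\frakc_c$ are comaximal and $\frakc\supseteq I_\Gamma^M$. Near
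$V_c\cap\Gamma$, the section $x_i$ is a unit multiple of $\ell_i-c_i\ell_0$.

Let $X_1$ be the normalization of $\Bl_\frakc X_0$, and put
$\cL=I_0^a\frakc\cO_{X_1}$. The $x_i$ are sections of $\cL$; let $H$ be their
zero scheme. Then
\begin{equation}
\label{equation:regularalongH}
X_1\text{ is regular at every point of }H.
\end{equation}
Indeed, over $X_0\smallsetminus\Gamma$ we have $X_1=X_0$. Over a point of
$V_c\cap\Gamma$, the $r$ sections cut out a regular subscheme of codimension
$r$ in $\Bl_\frakc X_0$. So $\Bl_\frakc X_0$ is regular along that subscheme,
and normalization changes nothing there.

Next we show that $\cL|_H$ is ample. Put $\cL_0=I_0^{a-1}\frakc\cO_{X_1}$. The
sections of $I_\Gamma^M\otimes\cO_{X_0}(a-1)$ give sections of $\cL_0$. Their
common zeros on $H$ lie over the finite set $\bigcup_cV_c\cap\Gamma$, and
$\cL_0$ is ample on the fibres of $X_1\to X_0$. By Lemma~\ref{lemma:fujita}, a
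power of $\cL_0|_H$ is globally generated. Now $\cL$ is the product of $\cL_0$
and the pull-back of $\cO_{X_0}(1)$. Therefore a power of $\cL|_H$ is globally
generated, and $\cL$ has positive degree on every curve in the closed fibre of
$H$. So $\cL|_H$ is ample.

By Lemma~\ref{lemma:fujita} again, a power of $\cL$ is globally generated. For
$j$ large and divisible, the ideal
$I=\homology^0(X_1,\cL^j)\subseteq I_0^{aj}$ has a normal blow-up $Y$, and there
is a birational morphism $\phi\colon X_1\to Y$ with connected fibres and
$\phi^*\cO_Y(1)=\cL^j$. On the punctured spectrum of $R$ we have $I=I_0^{aj}$.

A curve contracted by $\phi$ has $\cL$-degree zero, so it is not contained in
$H$. Some $x_i$ is therefore non-zero on it, and hence nowhere zero on it. Thus
the curve is disjoint from $H$. By Zariski's main theorem, $\phi$ is an
isomorphism over a neighbourhood of $\phi(H)$.
By~\eqref{equation:regularalongH}, $\Sing Y$ is disjoint from $\phi(H)$, which
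is the common zero set of the $r$ sections $x_i^j$ of the ample sheaf
$\cO_Y(1)$. It follows that $\Sing Y$ meets the closed fibre in dimension at
most $r-1$, that is, in codimension at least $h-r+1=d+1$ in $Y$.
\end{proof}

We pass from local rings to varieties by noetherian induction, as
in~\cite{Tem}.

\begin{proposition}
\label{proposition:global}
Assume $\Res(d)$ for $2\leq d\leq\delta$. Then every normal variety $X$ has a
normal blow-up, centred in $\Sing X$, that is regular in codimension $\delta$.
\end{proposition}

\begin{proof}
Let $\Bl_{I_0}X$ be a normal blow-up centred in $\Sing X$, for instance $X$
itself. Let $\Sigma\subseteq\Sing X$ be the image of the union of those
components of its singular locus that have codimension at most $\delta$. It
suffices to show that, if $\Sigma\neq\emptyset$, another choice of $I_0$ makes
$\Sigma$ strictly smaller.

Let $\xi$ be a generic point of $\Sigma$, $R=\cO_{X,\xi}$ and $h=\dim R\geq2$.
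Over the punctured spectrum of $R$, the blow-up is regular in codimension
$\delta$. Apply Proposition~\ref{proposition:pinch} successively with
$d=2,\ldots,\min\{\delta,h\}$. No step changes the blow-up over the punctured
spectrum, so after step $d$ the singular locus has codimension greater than
$d$. We obtain an ideal $I\subseteq I_0^eR$, with $I_0^eR/I$ of finite length,
whose blow-up is normal and regular in codimension $\delta$.

Let $I_1\subseteq I_0^e$ be the ideal sheaf of sections whose germ at $\xi$
lies in $I$. Its stalk at $\xi$ is $I$, and it equals $I_0^e$ outside
$\overline{\{\xi\}}$. By (B3), the normalization of $\Bl_{I_1}X$ is a blow-up
centred in $\Sing X$. The corresponding closed set is contained in $\Sigma$ and
does not contain $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:codim3} and
Corollary~\ref{corollary:isolated}]
The theorem follows from Propositions~\ref{proposition:res}
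and~\ref{proposition:global}. For the corollary, normalize first. Then (1) is
the theorem in dimension four, and (2) is Proposition~\ref{proposition:global}
with $\delta=n$.
\end{proof}

\section{Preliminaries, II}
\label{section:prelimsII}

A sequence of sections of line bundles is \emph{regular} if each is a
non-zero-divisor on the zero scheme, possibly empty, of the preceding ones. We
abbreviate `maximal Cohen-Macaulay' to MCM, and allow the stalks of an MCM
sheaf to be zero.

\subsection{A tower of blow-ups}

Start with $\bA^m=\Spec\mathbb Z[t_1,\ldots,t_m]$ and $E_1=V(t_1)$. For
$i=2,\ldots,m$ in turn, blow up $E_{i-1}\cap V(t_i)$ and call the exceptional
divisor $E_i$. Each centre is smooth of codimension two, and $E_i$ is the
scheme-theoretic preimage of $V(t_1,\ldots,t_i)$. The result
$g\colon\bB_m\to\bA^m$ is the blow-up of $\prod_{i=1}^m(t_1,\ldots,t_i)$.

We have $\RR g_*\cO=\cO$. Locally, $\bB_m$ is cut out of
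$\bA^{m-1}\times\bA^m$ by a regular sequence of length $m-1$. In particular $g$
has finite Tor-dimension and its relative dualizing sheaf $\omega_g$ is
invertible. Say that a point has \emph{level} $i$ if $i\geq0$ is maximal such
that $t_1,\ldots,t_i$ vanish there. Near a point of level at most one, $g$ is
an isomorphism. Over a point of level $i\geq2$ the fibre is an iterated
$\bP^1$-bundle of dimension $i-1$, whose function field is generated by
$t_2/t_1,\ldots,t_i/t_1$.

For functions $x_1,\ldots,x_m$ on a scheme $D$, put
\[
B(D;x_1,\ldots,x_m)=D\times_{\bA^m}\bB_m ,
\]
and write $g$ also for its projection to $D$. Multiplying the $x_i$ by units
does not change this $D$-scheme, so the definition extends to sections of line
bundles. By $\LL g^*$ we always mean
$-\otimes^{\LL}_{\cO_{\bA^m}}\cO_{\bB_m}$. By the projection formula,
$\RR g_*\LL g^*$ is the identity.

\begin{lemma}
\label{lemma:tower}
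Let $D$ be Cohen-Macaulay, $G$ an MCM sheaf on $D$ and
$B=B(D;x_1,\ldots,x_m)$. Suppose that either \textup{(a)} $x_1,\ldots,x_m$ is
regular, or \textup{(b)} $x_1=0$ and $x_2,\ldots,x_m$ is regular.
\begin{enumerate}
\item The $m-1$ local equations of $B$ in $\bA^{m-1}_D$ form a regular
sequence. Moreover $\LL g^*G=g^*G$ is MCM and $\RR g_*g^*G=G$.
\item In case \textup{(a)}, $x_1$ is a non-zero-divisor on $g^*G$, and $B$ is
the blow-up of $\prod_i(x_1,\ldots,x_i)$.
\item In case \textup{(a)}, suppose that $D$ is normal and that
$V(x_2,\ldots,x_i)$ is regular along $V(x_1,\ldots,x_i)$ for $2\leq i\leq m$.
Then $B$ is normal.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in B$ lie over a point $s$ of level $i\geq1$. The codimension of $y$ in
$\bA^{m-1}_D$ is at least $\dim\cO_{D,s}+(m-1)-(i-1)$. This is at least $m$ in
case (a) and at least $m-1$ in case (b). Over points of level zero, $B=D$. This
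gives (1), and shows in case (a) that $V(x_1)$ contains no component of $B$,
which gives (2).

For (3), $B$ is Cohen-Macaulay, so it suffices to consider a point $y$ of
codimension one in $B$. We may assume that $i\geq2$. By the estimate above,
$\dim\cO_{D,s}=i$ and $y$ is the generic point of its fibre. By hypothesis,
$\frakm_s=(z,x_2,\ldots,x_i)$ for some $z$. Write
$x_1=\beta z+\sum_{j=2}^i\beta_jx_j$. In $\cO_{B,y}$ we have $x_j=y_jx_1$,
where the residues of the $y_j$ are algebraically independent over the residue
field of $s$. Hence $1-\sum\beta_jy_j$ is a unit and $x_1\in z\cO_{B,y}$. Since
the fibre is reduced, $\frakm_y=\frakm_s\cO_{B,y}=(z)$.
\end{proof}

\subsection{Deep sequences}

\begin{definition}
A property holds \emph{for all sufficiently deep sequences} $x_2,\ldots,x_m$ on
$D$ if the following is true. There is an ideal sheaf $\fraka_2$ with
$V(\fraka_2)$ nowhere dense in $D$ such that, for every line bundle $L$ and
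every non-zero-divisor $x_2\in\homology^0(D,\fraka_2\otimes L)$, the property
holds for all sufficiently deep sequences $x_3,\ldots,x_m$ on $V(x_2)$. For the
empty sequence this means that the property holds.
\end{definition}

The $x_i$ are sections on $D$, and the conditions are imposed on their
restrictions. The next proposition plays the role of the main technical results
of~\cite{Kaw00,Kaw02}.

\begin{proposition}
\label{proposition:deep}
Let $D$ be a Gorenstein scheme of dimension at most $m-1$ with an ample line
bundle, and let $Q$ be a coherent sheaf on $D$. For all sufficiently deep
sequences $x_2,\ldots,x_m$, the sheaf $g^*Q$ on $B(D;0,x_2,\ldots,x_m)$ is MCM,
and $Q\to\RR g_*g^*Q$ is an isomorphism.
\end{proposition}

\begin{proof}
Use induction on $m$. If $m=1$, then $\dim D\leq0$ and $g$ is the identity. Let
$m\geq2$.

The total ring of fractions $K$ of $D$ is self-injective, so $Q_K$ is an
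$(m-1)$-st syzygy of a finite $K$-module. Extend that module to a coherent
sheaf, and let $G_0$ be its $(m-1)$-st syzygy in a resolution by sums of line
bundles. Then $G_0$ is MCM, and by Schanuel's lemma
$Q\oplus\cO_D^a$ and $G_0\oplus\cO_D^b$ are generically isomorphic for some
$a,b$. We may replace $Q$ by $Q\oplus\cO_D^a$. Clearing denominators with the
ample line bundle, we get a generic isomorphism $\alpha\colon Q\to G$ with $G$
MCM. Put
\[
N=\coker\alpha,\qquad\fraka_2=\Ann(\ker\alpha)\cdot\Ann(N).
\]
Let $x=x_2$ be a non-zero-divisor in a twist of $\fraka_2$, and put $D_2=V(x)$.
By induction, the proposition holds for $Q/xQ\oplus N$ on $D_2$, for all
sufficiently deep $x_3,\ldots,x_m$. Fix such a sequence.

The assertions are local on $D$, so assume that $D$ is affine and that the line
bundles are trivial. By the definition of $\fraka_2$, there is
$\beta\colon G\to Q$ with $\beta\alpha=x$.

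The first stage of the tower is $V(xu)\subseteq\bP^1_D$, where $(u:w)$ are the
coordinates with $t_1w=t_2u$. The equation of $E_2$ restricts to $x$ on
$V(u)\cong D$ and to $0$ on $V(x)=\bP^1_{D_2}$. The preimages of these two
subschemes in $B=B(D;0,x_2,\ldots,x_m)$ are therefore
\[
B'=B(D;x,x_3,\ldots,x_m)\qquad\text{and}\qquad
B''=B(\bP^1_{D_2};0,x_3,\ldots,x_m).
\]
By Lemma~\ref{lemma:tower}, both have pure codimension zero in $B$, so MCM
sheaves on them are MCM on $B$. Write $g'\colon B'\to D$ and $\cF=g^*Q$.

The sheaf $\cF/x\cF$ is the pull-back of $Q/xQ$ to $B''$. Over each standard
chart of $\bP^1$ we have $B''=\bA^1\times B(D_2;0,x_3,\ldots,x_m)$. Hence
$\cF/x\cF$ is MCM, $\RR g_*(\cF/x\cF)=Q/xQ$, and $u$ is a non-zero-divisor on
$\cF/x\cF$. The last fact gives $x\cF\cap u\cF=xu\cF=0$. Since
$\cF/u\cF=g'^*Q$, we get $x\cF\cong x\,g'^*Q$.

Multiplication by $x$ and $g'^*\alpha$ have the same kernel on $g'^*Q$, because
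$\beta\alpha=x$ and $x$ is a non-zero-divisor on $g'^*G$. So there is an exact
sequence
\[
0\to x\cF\to g'^*G\to g'^*N\to0 .
\]
The middle term is MCM on $B'$. The last term is MCM on the Cartier divisor
$V(x)=B(D_2;0,x_3,\ldots,x_m)$ of $B'$. Hence $x\cF$ is MCM, and
\[
\RR g_*(x\cF)=\ker(G\to N)=\image\alpha\cong xQ,
\]
compatibly with the natural maps from $Q$. Both assertions now follow by
comparing $0\to x\cF\to\cF\to\cF/x\cF\to0$ with $0\to xQ\to Q\to Q/xQ\to0$.
\end{proof}

\section{Proofs of Theorems~\ref{theorem:rees} and~\ref{theorem:local}}
\label{section:rees}

\begin{setup}
\label{setup:cm}
Let $X$ be either a normal variety or the spectrum of a ring as in
Theorem~\ref{theorem:local}, and let $n=\dim X$. Let $E$ be an effective
Cartier divisor such that $X\smallsetminus E$ is Cohen-Macaulay. Put
$Z=E\cap\Sing X$ and $m=n-1$.
\end{setup}

\begin{proposition}
\label{proposition:cm}
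Assume Setup~\ref{setup:cm}. There is a blow-up $\pi\colon Y\to X$, centred in
$E$, such that $Y$ is normal and Cohen-Macaulay and $\RR\pi_*\cO_Y=\cO_X$. If
$\omega_X$ is invertible, then $Y$ is Gorenstein.
\end{proposition}

\begin{proof}
We may assume that $X$ is not Cohen-Macaulay, so that $n\geq3$ and
$Z\neq\emptyset$. Embed $X$ as a closed subscheme of codimension $c\geq n$ in a
scheme $S$. We take $S$ open in a projective space in the first case, and the
spectrum of a Gorenstein local ring in the second.

\emph{Step 1: the obstruction.} Put $\bD=\RR\mathcal Hom_S(-,\cO_S)[c]$. If the
support of a coherent sheaf $M$ has codimension at least $c+j$, then $\bD M$
lies in degrees $\geq j$. It lies in degree $j$ alone exactly when $M$ is
Cohen-Macaulay of pure codimension $c+j$. Write
$\omega_X=\mathcal H^0(\bD\cO_X)$. Dualizing
$\omega_X\to\bD\cO_X\to\tau_{\geq1}\bD\cO_X$ gives an exact triangle
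\begin{equation}
\label{equation:obstruction}
C\to\cO_X\to\bD\omega_X\to C[1],
\end{equation}
with $C$ supported in $Z$. Since $X$ satisfies Serre's condition $(S_2)$, local
duality shows that the support of $\mathcal H^i(\bD\cO_X)$ has codimension at
least $c+i+2$ for $i\geq1$. Hence $C$ lies in degrees $\geq2$.

By prime avoidance, there is a regular sequence of length $c+2$ on $S$ whose
zero scheme $D$ satisfies $X\cap D=Z$ as sets; here we use $c+2>n$. A bounded
coherent complex supported on a closed subscheme comes from a thickening of
it~\cite[Lemma~7.40]{Rou}. So, after replacing the equations of $D$ by powers,
$C$ is represented by a bounded above complex $F^\bullet$ of vector bundles on
$D$. This complex is exact in degrees $\leq1$. Put
\[
Q=\coker(F^1\to F^2).
\]
Note that $D$ is Gorenstein of dimension $n-2=m-1$.

\emph{Step 2: the ideal.} Replace $E$ by a multiple that contains the scheme
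$X\cap D$, and let $x_1$ be its equation. Choose sections $x_2,\ldots,x_m$ of
line bundles on $S$ such that:
\begin{enumerate}
\item[(i)] on $D$ they are sufficiently deep for
Proposition~\ref{proposition:deep} to hold for $Q$;
\item[(ii)] $x_1,\ldots,x_m$ is a regular sequence on $X\smallsetminus Z$;
\item[(iii)] $V(x_2,\ldots,x_i)\cap X_{\mathrm{reg}}$ is regular for every $i$.
\end{enumerate}
This can be done one section at a time by \S\ref{subsection:bertini}. Indeed,
put $D_{i-1}=D\cap V(x_2,\ldots,x_{i-1})$. Condition (i) asks that $x_i$ avoid
the generic points of $D_{i-1}$ and lie in an ideal $\fraka_i$ whose zero set
is nowhere dense in $D_{i-1}$. This zero set is disjoint from
$X\smallsetminus Z$. In the local case, $\dim D_{i-1}=n-i\geq1$, so we may take
$\fraka_i$ proper. We then apply the local Bertini theorem to the union of
$D_{i-1}$ and $X\cap V(x_2,\ldots,x_{i-1})$.

Let $\pi\colon Y\to X$ be the normalized blow-up of
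$\prod_{i=1}^m(x_1,\ldots,x_i)$. By (B3) it is a blow-up centred in $E$. The
remaining assertions are local on $X$. So assume that $S$ is affine and that
the $x_i$ are functions, and lift $x_1$ to a function on $S$ that vanishes on
$D$.

Embed $S$ in $\bA^m_S$ as the graph of $(x_1,\ldots,x_m)$. Let
$g\colon B=\bB_m\times S\to\bA^m_S$, and write $B_T=g^{-1}(T)$ for a subscheme
$T$ of $S$. Thus $B_T=B(T;x_1,\ldots,x_m)$. Put $c'=c+m$. On the Gorenstein
schemes $\bA^m_S$ and $B$, let $\bD=\RR\mathcal Hom(-,\cO)[c']$. This agrees
with the earlier $\bD$ for complexes on $S$, and it commutes with $\LL g^*$
because $g$ has finite Tor-dimension.

By Lemma~\ref{lemma:tower}, $B_D$ is Cohen-Macaulay of pure codimension $c'+2$
in $B$. By the same lemma, $B_{X\smallsetminus Z}$ has codimension $c'$, is
normal, and equals $\pi^{-1}(X\smallsetminus Z)$. Since $B_Z\subseteq B_D$,
\begin{equation}
\label{equation:small}
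\pi^{-1}(Z)\text{ has codimension at least two in }Y.
\end{equation}

\emph{Step 3: a Cohen-Macaulay sheaf.} Put $P=\tau_{\leq1}\LL g^*C$, and let
$\cA$ be the cone of the composite $P\to\LL g^*C\to\LL g^*\cO_X$. Then $\cA$
lies in degrees $\leq0$ and is supported on $B_X$, which has codimension $c'$.

By Lemma~\ref{lemma:tower}(1), $\LL g^*C=g^*F^\bullet$ and
$\LL g^*Q[-2]=g^*F^{\leq2}$. So there is a triangle
$P\to\LL g^*Q[-2]\to g^*Q[-2]\to P[1]$. By (i), its second map becomes an
isomorphism after applying $\RR g_*$. Hence $\RR g_*P=0$, and
\begin{equation}
\label{equation:acyclic}
\RR g_*\cA=\cO_X .
\end{equation}

From~\eqref{equation:obstruction} and the octahedral axiom we get a triangle
\[
\tau_{\geq2}\LL g^*C\to\cA\to\LL g^*\bD\omega_X\to(\tau_{\geq2}\LL g^*C)[1].
\]
The dual of the third term is $\LL g^*\omega_X$, which lies in degrees $\leq0$.
The first term is the bounded complex $g^*Q\to g^*F^3\to g^*F^4\to\cdots$,
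beginning in degree $2$. By (i), all its terms are Cohen-Macaulay of pure
codimension $c'+2$. The term in degree $j$ therefore has its dual in degree
$2-j\leq0$. Hence $\bD\cA$ lies in degrees $\leq0$.

On complexes supported in codimension at least $c'$, the functor $\bD$ takes
degrees $\leq0$ to degrees $\geq0$. Apply this to $\cA$ and to $\bD\cA$. Both
are concentrated in degree zero. That is, $\cA$ is a Cohen-Macaulay sheaf of
pure codimension $c'$.

\emph{Step 4: conclusion.} Let $\iota$ be the inclusion of
$B\smallsetminus B_Z$ in $B$, and let $\nu\colon Y\to B$ be the natural finite
map. Since $P$ is supported in $B_Z$, Lemma~\ref{lemma:tower}(1) gives
$\iota^*\cA=\cO_{B_{X\smallsetminus Z}}$. The sheaf $\cA$ has depth at least
two along $B_Z$. Together with~\eqref{equation:small} and the normality of $Y$,
this gives
\[
\cA=\iota_*\cO_{B_{X\smallsetminus Z}}=\nu_*\cO_Y .
\]
So $Y$ is Cohen-Macaulay, and $\RR\pi_*\cO_Y=\cO_X$
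by~\eqref{equation:acyclic}.

Suppose that $\omega_X$ is invertible. By Lemma~\ref{lemma:tower}(1) and
adjunction, $\omega_Y$ agrees with the line bundle
$\pi^*\omega_X\otimes\nu^*\omega_g$ outside $\pi^{-1}(Z)$.
By~\eqref{equation:small} the two agree everywhere, so $Y$ is Gorenstein.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:local}]
Choose $f\neq0$ such that $R_f$ is regular. Apply
Proposition~\ref{proposition:cm} with $E=V(f)$, and then
Lemma~\ref{lemma:lipman}.
\end{proof}

To prescribe the radical, we must first turn $V(\fraka)$ into a divisor without
creating cohomology. The construction is modelled on the $p_g$-ideals of
dimension two.

\begin{lemma}
\label{lemma:divisor}
Let $X$ be a normal affine variety and $W\subsetneq X$ a closed set. There is
an ideal $I$ with $V(I)=W$ such that $Y=\Bl_IX$ is normal and
$\homology^i(Y,\cO_Y)=0$ for $i>0$.
\end{lemma}

\begin{proof}
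By \S\ref{subsection:bertini}, there is a non-zero $x\in I_W$ such that
$V=V(x)$ is normal outside $W$. Apply (B3) to the closure of
$V\smallsetminus W$ and to the ideal induced by $I_W$. Take the preimage in
$\cO_X$ of the resulting ideal and multiply it by $I_W$. This gives an ideal
$\frakb$ with $V(\frakb)=W$ such that $\widetilde V=\Bl_\frakb V$ is normal.

Put $I=(x)+\frakb^N$ with $N\gg0$. By Lemma~\ref{lemma:artinrees},
$\widetilde V$ is the Cartier divisor on $\Bl_IX$ defined by the section $xt$
of $\cO(1)$. Hence $\Bl_IX$ is normal along $\widetilde V$. On its
normalization $Y$ we therefore have exact sequences
\[
0\to\cO_Y(j-1)\to\cO_Y(j)\to\cO_{\widetilde V}(j)\to0 .
\]
Here $\cO_{\widetilde V}(j)=\frakb^{Nj}\cO_{\widetilde V}$. Since $N\gg0$, for
every $j\geq1$ this sheaf has no higher cohomology, and $I^j$ surjects onto its
global sections. So $\homology^i(Y,\cO_Y(j-1))\to\homology^i(Y,\cO_Y(j))$ is
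injective for $i,j\geq1$. Serre vanishing gives $\homology^i(Y,\cO_Y)=0$ for
$i>0$. Finally, replace $I$ by $\overline{I^e}$ as in (B3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:rees}]
(2)$\implies$(1): For $\frakp\not\supseteq\fraka$, the ring $R_\frakp[t]$ is a
localization of $\Rees(I)$.

(1)$\implies$(2): Write $R$ as a localization of the coordinate ring of a
normal affine variety $X$. Let $W$ be the union of the closure of $V(\fraka)$
and the non-Cohen-Macaulay locus of $X$. By (1), $W$ meets $\Spec R$ in
$V(\fraka)$. Let $X_1=\Bl_{I_1}X$ be as in Lemma~\ref{lemma:divisor}, and apply
Proposition~\ref{proposition:cm} to $X_1$ and the divisor $V(I_1\cO_{X_1})$. We
get a normal Cohen-Macaulay variety $Y$ with $\homology^i(Y,\cO_Y)=0$ for
$i>0$. By (B1), $Y=\Bl_{I_2}X$ with $V(I_2)\subseteq W$. Since $I_1\cO_Y$ is
invertible, $Y$ is also the blow-up of $I_1I_2$, whose zero set is $W$. By
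Lemma~\ref{lemma:lipman}, we may take $I=(I_1I_2)^NR$ with $N\gg0$.
\end{proof}

\section{Proof of Theorem~\ref{theorem:gorenstein}}
\label{section:gorenstein}

By Proposition~\ref{proposition:cm}, it remains to make the canonical sheaf
invertible. An anticanonical pencil does this once the variety is regular in
codimension two.

\begin{lemma}
\label{lemma:pencil}
Let $X$ be a normal variety that is regular in codimension two, and let $E$ be
an effective Cartier divisor. Suppose that $\omega_{X\smallsetminus E}$ extends
to a line bundle on $X$. Then $X$ has a normal blow-up $X'$, centred in $E$,
with $\omega_{X'}$ invertible.
\end{lemma}

\begin{proof}
There is a Weil divisor $\Delta$ supported on $E$ such that $K_X+\Delta$ is
Cartier. Adding a multiple of $E$, we may assume that $\Delta\geq0$. Let $L$ be
sufficiently ample, and let $s$ be a general section of
$\cO_X(\Delta)\otimes L$. Its divisor $\Delta'$ is regular on
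$X_{\mathrm{reg}}$ and has no component in common with $\Delta$. Consider the
fractional ideal
\[
J=\cO_X+sL^{-1}\subseteq\cO_X(\Delta),
\]
and let $\sigma\colon X'\to X$ be its normalized blow-up. For $N\gg0$, the
sheaf $J\cO_X(-NE)$ is an ideal that is trivial outside $E$. So $\sigma$ is a
blow-up centred in $E$, by (B3).

Since $J$ is locally generated by two elements, the fibres of $\sigma$ have
dimension at most one. As $\Sing X$ has codimension at least three,
$\sigma^{-1}(\Sing X)$ has codimension at least two.

On $X_{\mathrm{reg}}$ we have $J=(x_1,x_2)\cO_X(\Delta)$, where $x_1$ and $x_2$
are local equations of $\Delta$ and $\Delta'$. By Lemma~\ref{lemma:tower}, the
blow-up of the regular sequence $x_1,x_2$ is already normal. If $F$ is its
exceptional divisor, then over $X_{\mathrm{reg}}$
\[
\omega_{X'}=\sigma^*\omega_X\otimes\cO(F)
=\sigma^*\cO_X(K_X+\Delta)\otimes(J\cO_{X'})^{-1}.
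\]
The right side is a line bundle on all of $X'$. It agrees with the reflexive
sheaf $\omega_{X'}$ outside a set of codimension at least two, and hence
everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:gorenstein}]
Let $X_1$ be the normalized blow-up of the product of the ideal of $\Sing X$
and the first Fitting ideal of $\omega_X$. It is centred in $\Sing X$. The
preimage of $\Sing X$ is the support of an effective Cartier divisor $E$. The
pull-back of $\omega_X$, modulo torsion, is a line bundle that extends the
canonical sheaf of $X_1\smallsetminus E=X_{\mathrm{reg}}$.

By Theorem~\ref{theorem:codim3}, there is a normal blow-up $X_2\to X_1$ that is
regular in codimension two. By Lemma~\ref{lemma:pencil}, there is a normal
blow-up $X_3\to X_2$ with $\omega_{X_3}$ invertible. By
Proposition~\ref{proposition:cm}, there is a normal Gorenstein blow-up
$Y\to X_3$. Each of these is centred in the preimage of $E$, whose complement
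remains $X_{\mathrm{reg}}$. By (B1), $Y\to X$ is a blow-up centred in
$\Sing X$.
\end{proof}

\begin{thebibliography}{OWY17}

\bibitem[Bro83]{Bro}
M.~Brodmann.
\newblock Two types of birational models.
\newblock {\em Comment. Math. Helv.}, 58:388--415, 1983.

\bibitem[\v{C}es21]{Ces}
K.~\v Cesnavi\v cius.
\newblock Macaulayfication of Noetherian schemes.
\newblock {\em Duke Math. J.}, 170:1419--1455, 2021.

\bibitem[CP08]{CP08}
V.~Cossart and O.~Piltant.
\newblock Resolution of singularities of threefolds in positive
characteristic.~I.
\newblock {\em J. Algebra}, 320:1051--1082, 2008.

\bibitem[CP09]{CP09}
V.~Cossart and O.~Piltant.
\newblock Resolution of singularities of threefolds in positive
characteristic.~II.
\newblock {\em J. Algebra}, 321:1836--1976, 2009.

\bibitem[Ein00]{Ein}
L.~Ein.
\newblock Linear systems with removable base loci.
\newblock {\em Comm. Algebra}, 28:5931--5934, 2000.

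\bibitem[Fle77]{Fle}
H.~Flenner.
\newblock Die S\"atze von Bertini f\"ur lokale Ringe.
\newblock {\em Math. Ann.}, 229:97--111, 1977.

\bibitem[Fuj83]{Fuj}
T.~Fujita.
\newblock Semipositive line bundles.
\newblock {\em J. Fac. Sci. Univ. Tokyo Sect. IA Math.}, 30:353--378, 1983.

\bibitem[HWY02]{HWY}
N.~Hara, K.-i. Watanabe, and K.-i. Yoshida.
\newblock F-rationality of Rees algebras.
\newblock {\em J. Algebra}, 247:153--190, 2002.

\bibitem[Kaw00]{Kaw00}
T.~Kawasaki.
\newblock On Macaulayfication of Noetherian schemes.
\newblock {\em Trans. Amer. Math. Soc.}, 352:2517--2552, 2000.

\bibitem[Kaw02]{Kaw02}
T.~Kawasaki.
\newblock On arithmetic Macaulayfication of Noetherian rings.
\newblock {\em Trans. Amer. Math. Soc.}, 354:123--149, 2002.

\bibitem[KK21]{KoleyKummini}
M.~Koley and M.~Kummini.
\newblock $F$-rationality of Rees algebras.
\newblock {\em J. Algebra}, 571:151--167, 2021.

\bibitem[KK23]{KotalKummini}
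N.~Kotal and M.~Kummini.
\newblock Blow-up rings and $F$-rationality.
\newblock arXiv preprint, May 2023.

\bibitem[KW21]{KW}
J.~Koll\'ar and J.~Witaszek.
\newblock Resolution and alteration with ample exceptional divisor.
\newblock arXiv:2102.03162, 2021.

\bibitem[Lip78]{Lip78}
J.~Lipman.
\newblock Desingularization of two-dimensional schemes.
\newblock {\em Ann. of Math. (2)}, 107:151--207, 1978.

\bibitem[Lip94]{Lip94}
J.~Lipman.
\newblock Cohen-Macaulayness in graded algebras.
\newblock {\em Math. Res. Lett.}, 1:149--157, 1994.

\bibitem[OWY17]{OWY}
T.~Okuma, K.-i. Watanabe, and K.-i. Yoshida.
\newblock Rees algebras and $p_g$-ideals in a two-dimensional normal local
domain.
\newblock {\em Proc. Amer. Math. Soc.}, 145:39--47, 2017.

\bibitem[RG71]{RG}
M.~Raynaud and L.~Gruson.
\newblock Crit\`eres de platitude et de projectivit\'e.
\newblock {\em Invent. Math.}, 13:1--89, 1971.

\bibitem[Rou08]{Rou}
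R.~Rouquier.
\newblock Dimensions of triangulated categories.
\newblock {\em J. K-Theory}, 1:193--256, 2008.

\bibitem[Sei50]{Sei}
A.~Seidenberg.
\newblock The hyperplane sections of normal varieties.
\newblock {\em Trans. Amer. Math. Soc.}, 69:357--386, 1950.

\bibitem[Tem08]{Tem}
M.~Temkin.
\newblock Desingularization of quasi-excellent schemes in characteristic zero.
\newblock {\em Adv. Math.}, 219:488--522, 2008.

\bibitem[Tri94]{Tri}
V.~Trivedi.
\newblock A local Bertini theorem.
\newblock {\em Comm. Algebra}, 22:793--796, 1994; erratum, 25:1685--1686, 1997.

\end{thebibliography}
\end{document}
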